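# Gap Widths and Gap Labels at Every Coupling: The Kohmoto Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The discrete Schrödinger equation with a two-valued quasiperiodic potential $\pm\alpha$ has one spectral gap for each nonzero integer label $m$. We prove that its width equals $c_m(2\alpha)^{-\mu_m}$ up to a factor $(1+1/\alpha)^{\pm C(\mu_m+2)}$, where $C$ is an absolute constant. The exponent $\mu_m$ and the coefficient $c_m$ follow from the label by a finite algorithm. The estimate holds for every $\alpha>0$, every irrational frequency and every label. It gives the exact strong-coupling law of each gap, and a quantitative form of the theorem that all gaps are open. The Fibonacci chain is worked out explicitly.

## I. INTRODUCTION

In one dimension a periodic potential produces bands of extended states, whereas a random one localizes the states [1]. Quasiperiodic potentials fall between these cases, and their spectra are often Cantor sets. The usual setting is the tight-binding equation

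$$u_{n+1}+u_{n-1}+V_nu_n=Eu_n, \tag{1}$$

and the reference example is the Harper potential, a cosine with irrational frequency $\omega$ [2]. Its gaps are identified by the integrated density of states $N(E)$, which equals $\{m\omega\}$ on the gap with label $m$ (braces denote the fractional part). In strong-coupling perturbation theory this gap closes as the power $1-|m|$ of the potential strength.

We are concerned with the Kohmoto, or Sturmian, model [3],

$$V_n=\begin{cases}\alpha,&0\le\{n\omega\}<\omega,\\-\alpha,&\omega\le\{n\omega\}<1,\end{cases} \tag{2}$$

with $\alpha>0$ and $\omega\in(0,1)$ irrational. The choice $\omega=\gamma=(\sqrt5-1)/2$ is the Fibonacci chain. The spectrum is a Cantor set of zero measure [4], and the possible labels are those of the Harper case [5]. The function $N$ is continuous, and its points of increase form the spectrum. For $m\ne0$ we write

$$N^{-1}(\{m\omega\})=[E_-,E_+],\qquad w_m=E_+-E_- .$$

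Negi and Ramaswamy [6] studied these widths numerically for the Fibonacci chain. They found one gap that grows linearly with $\alpha$, two that tend to a constant width, and power-law decay for the rest. They expected the exponents to be related to the labels, but did not find the relation.

Whether $w_m>0$ has since been settled. Raymond [7] had proved it for $2\alpha>4$. It was proved at weak coupling for the golden mean and for quadratic irrationals in [8], where the gaps were also shown to open linearly. The Fibonacci chain at all couplings was treated in [9]. Band, Beckus and Loewy [10] then proved it for all $\alpha$ and $\omega$. Their theorem gives no size for the gaps.

Less is known about sizes. Perturbative renormalization predicts a hierarchy of widths and labels for Fibonacci chains [11], without control of the errors. Rigorous band estimates at large coupling are given in [12] for the golden mean and in [13] for general $\omega$. The latter require $2\alpha\ge20$, and their upper and lower bounds differ by a factor of at least 3 per generation of bands even as $\alpha\to\infty$.

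Here we prove that

$$\left|\,\ln\frac{w_m}{c_m(2\alpha)^{-\mu_m}}\right|\le C\,(\mu_m+2)\,\ln\!\left(1+\frac1\alpha\right) \tag{3}$$

for all $\alpha$, $\omega$ and $m$, with explicit $\mu_m$ and $c_m$ and an absolute constant $C$. As $\alpha\to\infty$ this determines both the exponent and the coefficient of every gap. At fixed $\alpha$ it bounds every gap from above and below. To our knowledge, no lower bound was available for general frequencies at small or intermediate coupling. The proof does not use the results of [7–10] on the opening of gaps.

Section II derives an exact equation for the Bloch phases of periodic approximants at a gap edge. Section III contains the proof of Eq. (3) and its application to the Fibonacci chain. Section IV is a summary.

## II. BLOCH PHASES OF PERIODIC APPROXIMANTS

We first organize the labels by a construction that involves only $\omega$. It is a rearrangement of Raymond's hierarchy of bands [7], carried out on the values of $N$.

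A *cell* is a closed interval $J$ together with a *step* $\delta>0$. Round 0 has two cells: $[0,1-\omega]$ with step $\omega$, and $[1-\omega,1]$ with step $1-\omega$. We regard the point $1-\omega$ as a cut made in round $-1$. The rule is:

> Cut a cell at every interior point whose distance from either end is a multiple of $\delta$. Each piece $J'$ becomes a cell of the next round, with step $\delta-|J'|$.

Put $\xi=1+|J|/\delta$ and $a=\lfloor\xi\rfloor$. There are $2a-1$ pieces, of lengths alternately $\{\xi\}\delta$ and $(1-\{\xi\})\delta$. If $a=1$, the cell is its own single piece. From left to right, the pieces are given the *digits*

$$(b,l)=(a+1,1),\ (a,1),\ (a+1,2),\ \dots,\ (a,a-1),\ (a+1,a). \tag{4}$$

Thus $b\ge2$ and $1\le l<b$. The piece $(b,l)$ has step $|b-\xi|\delta$ and midpoint $\operatorname{mid}J+(l-b/2)\delta$. Its own value of $\xi$ is $1/|b-\xi|$, so $\xi$ is always irrational.

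A *path* is a nested sequence of cells $(J_j,\delta_j)$, one from each round $j\ge0$. Let $(b_j,l_j)$ be the digit of $J_{j+1}$ in $J_j$. With $\delta_{-1}=1$ we have $|J_j|=\delta_{j-1}-\delta_j$ and $\xi_j=\delta_{j-1}/\delta_j$. The steps tend to zero. Otherwise $\xi_j\to1$ and $|J_j|\to0$, although a cell with $\xi<2$ is not cut.

For $v=(p,q)\in\mathbb Z^2$ put $D(v)=q\omega-p$. Given a path, set $v_{-1}=(1,0)$. Set $v_0=(0,1)$ if $J_0$ is the left cell and $v_0=(1,1)$ if it is the right one. Writing $v_j=(p_j,q_j)$ and $D_j=D(v_j)$, define

$$v_{j+1}=b_jv_j-\varepsilon_jv_{j-1},\qquad \varepsilon_j=\operatorname{sgn}(D_{j-1}D_j). \tag{5}$$

By induction, $|D_j|=\delta_j$ and $\varepsilon_{j+1}\delta_{j+1}=b_j\delta_j-\delta_{j-1}$. In particular, $\varepsilon_{j+1}=1$ exactly when $b_j=\lceil\xi_j\rceil$. Consecutive vectors form a basis of $\mathbb Z^2$. Since $q_{j+1}-q_j\ge q_j-q_{j-1}$, we have $q_j\ge j+1$. The fractions $p_j/q_j\in[0,1]$ are the convergents of a semi-regular continued fraction for $\omega$.

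Throughout, $\psi_j=\pi/2-\theta_j$, with $\theta_{-1}=\pi$.

**Lemma 1.** *Let an irrational $\nu$ lie in every cell of a path, and put $\theta_j=\pi\{q_j\nu\}$ for $j\ge0$. Then*

$$b_j\theta_j+\varepsilon_j\psi_{j-1}+\psi_{j+1}=\pi l_j, \tag{6}$$

$$\delta_{j-1}\psi_j-\varepsilon_j\delta_j\psi_{j-1}=\pi(\operatorname{mid}J_j-\nu). \tag{7}$$

*Proof.* Start from $\theta_0=\pi\nu$ and use Eq. (6) to define the later angles. By Eq. (5), $\theta_j\equiv\pi q_j\nu \pmod\pi$.

Equation (7) holds at $j=0$ for both initial cells. In passing from $j$ to $j+1$, each side increases by $\pi\delta_j(l_j-b_j/2)$, so it holds for all $j$. Since $\nu\in J_j$, it implies

$$\delta_{j-1}|\psi_j|\le\tfrac\pi2(\delta_{j-1}-\delta_j)+\delta_j|\psi_{j-1}|.$$

Hence $|\psi_j|\le\pi/2$ by induction, and $\theta_j=\pi\{q_j\nu\}$. ∎

**Lemma 2.** *Let $m\neq0$ and $\nu=\{m\omega\}$.*

(i) *The point $\nu$ is a cut in exactly one round, which we denote by $\mu=\mu_m\ge-1$.*

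(ii) *If $\nu$ is the left end of $J_j$, then $0<mD_j<1$. If it is the right end, then $-1<mD_j<0$.*

(iii) *If $\mu\ge0$, then $q_\mu\le|m|$ and $1/\delta_{\mu-1}\le|m|<2/\delta_\mu$.*

*Proof.* (i) Take a path containing $\nu$. Its angles in Lemma 1 are $\theta_j=\pi\{mD_j\}$. Once $|m|\delta_{j-1}<1$, we have $\psi_i=\pi\operatorname{sgn}(mD_i)(\frac12-|m|\delta_i)$ for $i=j-1,j$. The left side of Eq. (7) is then $\pm\pi|J_j|/2$, so $\nu$ is an end of $J_j$. A point that has been cut is never again interior to a cell.

(ii) Suppose $\nu$ is the left end, and continue the path through leftmost pieces. Then $\varepsilon_i=1$ for $i>j$, and Eq. (7) shows that $\{mD_i\}/\delta_i$ is constant for $i\ge j$. The ratio $mD_i/\delta_i$ is also constant. The integers $\lfloor mD_i\rfloor$ are therefore proportional to $\delta_i$, which tends to zero, so they all vanish. At a right end, the same argument with $1-\{mD_i\}$ gives $\lceil mD_i\rceil=0$.

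(iii) The point $\nu$ is interior to $J_\mu$, so the proof of (i) gives $|m|\delta_{\mu-1}\ge1$. One of the two pieces adjacent to $\nu$ has step at least $\delta_\mu/2$, so (ii) gives $|m|\delta_\mu<2$.

All ends of cells lie in $\mathbb Z+\omega\mathbb Z$. Suppose $\nu$ is at distance $k\delta_\mu$, $k\ge1$, from the left end of $J_\mu$, and that this end is $m_0\omega$ modulo 1. Then $m=m_0+kq_\mu\operatorname{sgn}D_\mu$, and $m_0D_\mu\ge0$ by (ii). Hence $|m|\ge q_\mu$. For the right end both signs are reversed. ∎

We now turn to the Schrödinger equation. For coprime $0\le p\le q$, let $v=(p,q)$ and replace $\omega$ by $p/q$ in Eq. (2). Let $N_v$ be the resulting integrated density of states, and let $t_v(E)$ be the trace of the product over one period of the matrices

$$\begin{pmatrix}V_n-E&-1\\1&0\end{pmatrix}.$$

These are the transfer matrices of Eq. (1) after the substitution $u_n\to(-1)^nu_n$. Thus $t_{(0,1)}=-\alpha-E$ and $t_{(1,1)}=\alpha-E$. We also set $t_{(1,0)}=2$ and $t_{-v}=t_v$.

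Three standard facts are needed [3,4,7,14].

1. On the spectrum of the periodic chain, $t_v=2\cos(\pi qN_v)$. For irrational $\nu\in(0,1)$, the equation $N_v(E)=\nu$ has one solution. It lies inside a band and depends continuously on $\alpha\ge0$.

2. $N_v\to N$ uniformly as $p/q\to\omega$. Indeed, the frequencies of finite words converge, hence so do the moments of the density of states, and $N$ is continuous.

3. If $v,v'$ form a basis of $\mathbb Z^2$, then

$$t_{v+v'}+t_{v-v'}=t_vt_{v'}. \tag{8}$$

The trace-map invariant is $t_v^2+t_{v'}^2+t_{v+v'}^2-t_vt_{v'}t_{v+v'}=4+4\alpha^2$. Thus $t_{v+v'}$ and $t_{v-v'}$ are, in some order, the two numbers

$$\tfrac12t_vt_{v'}\pm2\sqrt{\alpha^2+(1-t_v^2/4)(1-t_{v'}^2/4)}. \tag{9}$$

When $|t_v|<2$, Eq. (8) makes $t_{iv+v'}$ a sinusoid in $i$, as is familiar from the action of Dehn twists on traces [15]. Its phase and amplitude will be expressed through

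$$\Phi(\theta,\psi)=\arcsin\frac{\sin\theta\,\sin\psi}{\sqrt{\alpha^2+\sin^2\theta}},\qquad \rho(\theta)=\frac{2\sqrt{\alpha^2+\sin^2\theta}}{\sin\theta}, \tag{10}$$

for $0<\theta<\pi$ and $|\psi|\le\pi/2$. Note that $\rho\sin\Phi=2\sin\psi$, that $\Phi$ is odd in $\psi$, and that $\Phi=\psi$ at $\alpha=0$.

We write $X\approx Y$ if $(1+1/\alpha)^{-C}Y\le X\le(1+1/\alpha)^{C}Y$. Here and below, $c$ and $C$ denote positive absolute constants. When $\alpha$ is bounded by an absolute constant, every fixed power of $\alpha$ and every absolute constant is $\approx1$.

**Lemma 3.** *Let $\alpha>0$, let $1\le l<b$ be integers, and put $\theta^*=\pi l/b$. For $\psi,\psi'\in[-\pi/2,\pi/2]$, the equation*

$$b\theta+\Phi(\theta,\psi)+\Phi(\theta,\psi')=\pi l \tag{11}$$

*has exactly one solution $\theta=F(\psi,\psi')$ in $(0,\pi)$. It satisfies*

$$|\theta-\theta^*|\le\min\Big(\frac\pi b,\frac{2\sin\theta}{b\alpha}\Big),\qquad \frac{\sin\theta^*}{1+1/\alpha}\le\sin\theta\le\min\Big(3,1+\frac3\alpha\Big)\sin\theta^*. \tag{12}$$

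*The function $F$ is smooth and nonincreasing in each variable, and*

$$|\partial_\psi F|+|\partial_{\psi'}F|\le\beta:=\frac{2\sqrt{1+\alpha^2}}{2+\alpha^2}<1,\qquad |\partial_{\psi'}F|\approx\frac{\sin\theta^*\cos\psi'}{b\alpha}. \tag{13}$$

*Proof.* We have $|\Phi|\le\arctan(\sin\theta/\alpha)$. The left side of Eq. (11) therefore tends to $0$ and $b\pi$ at the ends of $(0,\pi)$, so a solution exists. The same bound gives the first part of Eq. (12). The second part follows from the first and from $\sin\theta^*\ge2/b$.

Differentiation gives

$$\kappa:=\partial_\psi\Phi=\frac{\sin\theta\cos\psi}{\sqrt{\alpha^2+\sin^2\theta\cos^2\psi}},\qquad \partial_\theta\Phi=(1-\kappa^2)\cot\theta\,\sin\Phi\cos\Phi. \tag{14}$$

Thus $0\le\kappa\le(1+\alpha^2)^{-1/2}$. Substituting for $\Phi$ shows also that $|\partial_\theta\Phi|\le1/\alpha$.

Let $B$ be the $\theta$-derivative of the left side of Eq. (11) at a solution. By the symmetry $(\theta,l,\psi,\psi')\to(\pi-\theta,b-l,-\psi,-\psi')$ we may assume $\theta\le\pi/2$. Then $\partial_\theta\Phi$ can be negative only if $\Phi<0$. In that case Eq. (11) gives $b\theta>\pi/2+|\Phi|$, so

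$$\cot\theta\,\sin|\Phi|\cos\Phi\le b\,\frac{\min(|\Phi|,1/2)}{\pi/2+|\Phi|}<\frac b4 .$$

Applying this to both terms, with $\kappa'$ the value of $\kappa$ at $\psi'$, we obtain

$$B\ge\frac b4\,(2+\kappa^2+\kappa'^2).$$

The derivative is positive at every solution, so the solution is unique and smooth, with $\partial_\psi F=-\kappa/B$ and $\partial_{\psi'}F=-\kappa'/B$.

Since $b\ge2$ and $2\kappa\le\beta(1+\kappa^2)$, we get $\kappa+\kappa'\le\beta B$. Finally, $B\ge b/2$ and $|B-b|\le2/\alpha$ imply $B\approx b$. Together with Eqs. (12) and (14), this proves the last assertion. ∎

A cut $\nu=\{m\omega\}$ lies on exactly two paths. They coincide through round $\mu$, after which the *left path* has $\nu$ as its right end and the *right path* has $\nu$ as its left end.

**Proposition 4.** *Take $E=E_-$ with the left path, or $E=E_+$ with the right path. Put $k_j=\lfloor q_j\nu\rfloor$ for $j\ge0$, and $k_{-1}=-1$. There are $\theta_j\in(0,\pi)$ such that, for all $j\ge0$ and $0\le i\le\lceil\xi_j\rceil$,*

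$$t_{v_j}(E)=2(-1)^{k_j}\cos\theta_j, \tag{15}$$

$$t_{iv_j-\varepsilon_jv_{j-1}}(E)=(-1)^{ik_j+k_{j-1}}\varepsilon_j\,\rho(\theta_j)\sin\big(i\theta_j+\varepsilon_j\Phi(\theta_j,\psi_{j-1})\big), \tag{16}$$

$$b_j\theta_j+\varepsilon_j\Phi(\theta_j,\psi_{j-1})+\Phi(\theta_j,\psi_{j+1})=\pi l_j. \tag{17}$$

*Proof.* We first take any irrational $\nu'\in(0,1)$, a path containing it, and the integers $k_j=\lfloor q_j\nu'\rfloor$. Fix $n\ge1$, and let $E(\alpha)$ solve $N_{v_n}(E)=\nu'$.

At $\alpha=0$ every $N_v$ is the free integrated density of states, so $t_v=2\cos\pi q\nu'$ and Eq. (15) holds with $\theta_j=\pi\{q_j\nu'\}$. Now increase $\alpha$ for as long as $|t_{v_j}|<2$ for $0\le j\le n$. Equation (15) defines continuous phases, and $\theta_n$ stays constant. We verify the other two equations for $j<n$.

For $i=0$, Eq. (16) is Eq. (15) at $j-1$. For $i=1$ it reads

$$t_{v_j-\varepsilon_jv_{j-1}}=2(-1)^{k_j+k_{j-1}}\Big[\cos\theta_j\cos\theta_{j-1}+\varepsilon_j\sqrt{\alpha^2+\sin^2\theta_j\sin^2\theta_{j-1}}\Big]. \tag{18}$$

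For $j=0$ this is the identity $t_{(1,1)}-t_{(0,1)}=2\alpha$. For $j\ge1$ the right side is one of the two values in Eq. (9). It is the correct one at $\alpha=0$, and the two values never meet, so it remains correct. Both sides of Eq. (16) obey the recurrence $f_{i+1}=t_{v_j}f_i-f_{i-1}$, so that equation holds for all $i$.

Putting $i=b_j$ and comparing with Eq. (15) at $j+1$ gives

$$\sin\big(\pi l_j-b_j\theta_j-\varepsilon_j\Phi(\theta_j,\psi_{j-1})\big)=\pm\sin\Phi(\theta_j,\psi_{j+1}),$$

with a sign independent of $\alpha$. At $\alpha=0$ both arguments equal $\psi_{j+1}$ by Eq. (6). This number is nonzero because $\nu'$ is irrational, so the sign is $+$. Since $|\Phi(\theta_j,\psi_{j+1})|<\pi/2$, continuity keeps the two arguments equal. This is Eq. (17).

By Eq. (12), the phases with $j<n$ cannot approach $0$ or $\pi$ as $\alpha$ approaches a positive value. The continuation therefore reaches every $\alpha>0$.

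Now fix $\alpha$ and let $n\to\infty$ along a subsequence on which the energies converge. The limit satisfies $N(E)=\nu'$. It also satisfies Eqs. (15)–(17) for all $j$, since Eq. (12) keeps each phase in a compact subset of $(0,\pi)$.

Finally, let $\nu'$ increase to $\nu$. These energies tend to $E_-$. For each fixed $j$, the cell $J_j$ and the integer $k_j$ eventually agree with those of the left path of $\nu$, so the equations pass to the limit again. Letting $\nu'$ decrease to $\nu$ gives the statement for $E_+$. ∎

## III. THE KOHMOTO MODEL AND THE FIBONACCI CHAIN

The exponent in Eq. (3) is the round $\mu=\mu_m$ in which $\{m\omega\}$ is cut. For $\mu\ge0$, let $(b_j,l_j)$, $0\le j<\mu$, be the digits leading to the cell in which the cut is made. Let $(b^-,l^-)$ and $(b^+,l^+)$ be the digits of the pieces immediately to the left and right of the cut. Define

$$c_m=2\Big(\cos\frac{\pi l^-}{b^-}-\cos\frac{\pi l^+}{b^+}\Big)\prod_{j=0}^{\mu-1}\frac{2}{b_j}\sin^2\frac{\pi l_j}{b_j}. \tag{19}$$

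For $m=-1$, the only label with $\mu=-1$, put $c_m=1$.

**Theorem.** *There is an absolute constant $C$ such that Eq. (3) holds for every $\alpha>0$, every irrational $\omega\in(0,1)$ and every $m\ne0$.*

At large $\alpha$ the theorem follows from Eq. (17) alone. At small $\alpha$ we must also show that the two edges stay apart, uniformly in $\omega$ and $m$. Superscripts $\pm$ will refer to the two edges and their paths, and we put

$$d(v)=|t_v(E_+)-t_v(E_-)|.$$

**Lemma 5.** *With $\zeta=\min\{1,\frac12(\sqrt{1+\alpha^2}-1)\}$,*

$$M_0:=\max\{d(v_\mu),\,d(v^-_{\mu+1}),\,d(v^+_{\mu+1})\}\ge\frac{\zeta^2}{48}\Big(1+\frac\pi\zeta\Big)^{-8}. \tag{20}$$

*Proof.* We find a vector of controlled size whose traces at the two edges differ, and then transfer the difference back to round $\mu$.

*The two tails.* Call $(v_j^\pm)_{j>\mu}$ the two tails. On each, $b_j=\lceil\xi_j\rceil$ and hence $\varepsilon_{j+1}=1$. By Lemma 2(ii), $D$ has one sign on the first tail and the opposite sign on the second.

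Start from the pair $\{v_{\mu+1}^-,v_{\mu+1}^+\}$, whose members differ by $\pm v_\mu$, and run the Farey algorithm. A *move* adds the two members and discards the one on which $D$ has the same sign as on the sum. We write it as $x\to y=x+z$, with $z$ retained.

Then $x$ and $y$ are consecutive members of one tail, and $z$ belongs to the other. To see this, note that relative to either tail the current pair has the form

$$\{v_j,\ iv_j-\varepsilon_jv_{j-1}\},\qquad 1\le i<b_j.$$

This holds initially with $j=\mu+1$ and $i=1$, by Eq. (5). Each move increases $i$, until at $i=b_j$ the sign of $D$ changes and the pair becomes $\{v_{j+1},v_{j+1}-v_j\}$.

Write $\nu=m\omega+m'$ with $m'\in\mathbb Z$, and put $\tau_v=(-1)^{mp+m'q}t_v$. These traces still satisfy Eq. (8). We have

$$k_j=mp_j+m'q_j+\lfloor mD_j\rfloor,$$

and the last term is $0$ on the right tail and $-1$ on the left tail. A tail member $v=v_j^\pm$ therefore has $\tau_v=2\cos\vartheta_v$ at its own edge, with $\vartheta_v=\theta_j^+$ or $\pi-\theta_j^-$ respectively. For a move $x\to y=x+z$, Eq. (18) at the edge of $x$ and $y$ gives

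$$\tau_z=2\cos\vartheta_x\cos\vartheta_y+2\sqrt{\alpha^2+\sin^2\vartheta_x\sin^2\vartheta_y}\ \ge\ 2\cos(\vartheta_x-\vartheta_y)+4\zeta. \tag{21}$$

*Good moves.* Call a move *good* if $d(z)\le\zeta^2/3$. For such a move, Eq. (21) implies $\cos\vartheta_z\ge\cos(\vartheta_x-\vartheta_y)+\zeta$, and hence

$$|\vartheta_x-\vartheta_y|\ge\vartheta_z+\zeta. \tag{22}$$

Say that the move goes *down* if $\vartheta_y<\vartheta_x$, and *up* otherwise. This is in the spirit of Bowditch's orientation of the Farey tree [16].

A good upward move $x\to y$ cannot be followed by a good downward move. If the second move discards $z$, it would require $\vartheta_z>\vartheta_y$, contrary to Eq. (22). Suppose instead that it is $y\to y'=y+z$, and put $\varphi=\vartheta_y-\vartheta_z$. Then $\vartheta_x,\vartheta_{y'}\le\varphi-\zeta$. The identity $\tau_x+\tau_{y'}=\tau_y\tau_z$, at the edge of $x$, $y$ and $y'$, gives

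$$2\cos(\varphi-\zeta)\le2\cos\vartheta_y\cos\vartheta_z+\zeta^2/3\le2\cos\varphi+\zeta^2/3.$$

This is impossible, since $\zeta<\varphi<\pi$ implies

$$2\cos(\varphi-\zeta)-2\cos\varphi\ge4\sin^2(\zeta/2)\ge4\zeta^2/\pi^2.$$

The initial string of good moves thus consists of downward moves followed by upward moves. Let $h$ be the linear function equal to 1 on both initial vectors. For the current pair $\{x,z\}$ put $H=h(x)+h(z)$.

By Eq. (22), the quantity $h(x)\vartheta_z+h(z)\vartheta_x+\zeta H$ does not increase under a good downward move. Hence $H\le2+2\pi/\zeta$ at the end of the downward part.

Under a good upward move, $\vartheta_y+\zeta\ge(\vartheta_x+\zeta)+(\vartheta_z+\zeta)$. Each vector produced in the upward part is therefore a sum of at most $1+\pi/\zeta$ vectors from the pair at which that part began.

It follows that $H\le4(1+\pi/\zeta)^2$ throughout the string. Since $H$ increases at every move, there is a first move that is not good. At its start,

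$$H\le4(1+\pi/\zeta)^2,\qquad d(z)>\zeta^2/3. \tag{23}$$

*Transfer back.* Let $M$ be the maximum of $d$ over the two members of the current pair and their difference. Initially $M=M_0$ and $H=2$. We claim that always

$$M\le(H/2)^4M_0. \tag{24}$$

Divide the moves into maximal runs with the same retained vector $z$. In one run write $y_i=y_0+iz$. At its start $h(z)\ge h(y_0)$, so $i$ moves multiply $H$ by at least $1+i/2$.

Let $E$ be the edge of $z$ and $E'$ the other edge, and put $e_i=\tau_{y_i}(E)-\tau_{y_i}(E')$. By Eq. (8),

$$e_{i+1}=\tau_z(E)\,e_i-e_{i-1}+\big[\tau_z(E)-\tau_z(E')\big]\tau_{y_i}(E'),\qquad i\ge0.$$

Here $|\tau_z(E)|\le2$ and $|\tau_{y_i}(E')|\le2$. The homogeneous recurrence is solved by the Chebyshev polynomials $U_k(\tau_z(E)/2)$, which are bounded by $k+1$. With $M$ taken at the start of the run,

$$|e_i|\le\big[(i+1)+i+i(i+1)\big]M\le(1+i/2)^4M.$$

This proves Eq. (24). Combining it with Eq. (23) gives Eq. (20). ∎

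*Proof of the theorem.* For $m=-1$, Eq. (15) at $j=0$ gives $|w_m-2\alpha|<4$. Also $M_0=w_m$, so Lemma 5 supplies the lower bound at small $\alpha$. Hence $w_m\approx2\alpha$.

Now let $\mu\ge0$, and put

$$\Delta_j=\theta_j^+-\theta_j^-,\qquad Y_j=|\cos\theta_j^+-\cos\theta_j^-|.$$

Then $\Delta_{-1}=0$ and $w_m=2Y_0$.

*Rounds before the cut.* For $j<\mu$ the two edges have the same digit, so Eq. (17) reads $\theta_j^\pm=F(\varepsilon_j\psi_{j-1}^\pm,\psi_{j+1}^\pm)$ with the same function $F$. Integrating along the segment between the two arguments gives

$$\Delta_j=\varepsilon_jP_j\Delta_{j-1}+Q_j\Delta_{j+1},\qquad P_j,Q_j\ge0,\quad P_j+Q_j\le\beta,$$

where $P_j$ and $Q_j$ are the averages of $|\partial_\psi F|$ and $|\partial_{\psi'}F|$. If $|\Delta_{j-1}|\le|\Delta_j|$, then

$$(1-P_j)|\Delta_j|\le Q_j|\Delta_{j+1}|\le(1+P_j)|\Delta_j|,$$

and in particular $|\Delta_j|\le|\Delta_{j+1}|$. By induction these inequalities hold for all $j<\mu$. Since $1\pm\beta\approx1$, we obtain $|\Delta_j|\approx Q_j|\Delta_{j+1}|$.

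Put $\theta_j^*=\pi l_j/b_j$. Integrating the second part of Eq. (13) gives $Q_j|\Delta_{j+1}|\approx Y_{j+1}\sin\theta_j^*/(b_j\alpha)$. Every angle between $\theta_j^-$ and $\theta_j^+$ is a value of $F$, so Eq. (12) gives $Y_j\approx|\Delta_j|\sin\theta_j^*$. Therefore

$$Y_j\approx\frac{1}{2\alpha}\cdot\frac{2\sin^2\theta_j^*}{b_j}\;Y_{j+1},\qquad0\le j<\mu. \tag{25}$$

*The round of the cut.* Put

$$a=\lfloor\xi_\mu\rfloor\ge2,\qquad \theta_\pm^*=\frac{\pi l^\pm}{b^\pm},\qquad s=\sin\theta_-^*,\qquad G=\cos\theta_-^*-\cos\theta_+^*.$$

It remains to prove $Y_\mu\approx G$.

By Eq. (4), $\theta_+^*-\theta_-^*$ equals either $\theta_-^*/a$ or $(\pi-\theta_-^*)/(a+1)$. It therefore lies between $s/(a+1)$ and $\pi/(a+1)$. On $[\theta_-^*,\theta_+^*]$ the sine is at least $2/(a+1)$, so it is within a factor 3 of $s$. Thus $G\ge cs^2/a$.

Applying Eq. (12) at each edge gives

$$|Y_\mu-G|\le\frac{Cs^2}{a\alpha}\le\frac{C'G}{\alpha}. \tag{26}$$

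This proves the required upper bound for all $\alpha$, and the lower bound for $\alpha\ge\alpha_0:=2C'$.

Let $\alpha<\alpha_0$. By Eq. (12) and concavity, $\sin\theta\ge c\alpha s\ge c\alpha/a$ for $\theta$ between $\theta_\mu^-$ and $\theta_\mu^+$. On this interval,

$$\rho\le\frac{C}{\alpha s},\qquad|\rho'|\le\frac{\rho}{\sin\theta},\qquad|\partial_\theta\Phi|\le\frac1\alpha,\qquad|\partial_\psi\Phi|\le1.$$

At both edges, the traces of $v_{\mu+1}^\pm$ are given by Eq. (16) with $j=\mu$ and $i\in\{a,a+1\}$, and with the same sign factors. Using $|\Delta_{\mu-1}|\le|\Delta_\mu|$, we find

$$M_0\le\frac{Ca}{\alpha^2s}\,|\Delta_\mu|.$$

Lemma 5 gives $M_0\ge c\alpha^{20}$ in this range. Hence

$$Y_\mu\ge c\alpha s|\Delta_\mu|\ge c\alpha^{23}s^2/a.$$

The first inequality of Eq. (26) now gives $G\le C\alpha^{-24}Y_\mu$. So $Y_\mu\approx G$ for all $\alpha$. Multiplying this by the $\mu$ relations (25) proves Eq. (3). ∎

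Two consequences hold for every frequency. The first is the strong-coupling law

$$w_m=c_m(2\alpha)^{-\mu_m}\Big[1+O\Big(\frac{\mu_m+2}{\alpha}\Big)\Big],\qquad\alpha\ge\mu_m+2, \tag{27}$$

with an absolute implied constant. Lemma 2(iii) and $q_\mu\ge\mu+1$ give

$$\mu_m\le|m|-1,$$

so the exponent never exceeds the perturbative Harper value. Equality holds when $m\ge1$ and $1/(m+1)<\omega<1/m$. In that case the right initial cell has steps $1-(j+1)\omega$ and is first cut in round $m-1$, with one cut at $m\omega$.

The second consequence is a lower bound in terms of the label. Each factor in the product of Eq. (19) is at least $8/b_j^3\ge\xi_j^{-3}$. The prefactor is at least $8/[a(a+1)^2]\ge\xi_\mu^{-3}$. Hence $c_m\ge\delta_\mu^3$. Since $q_\mu\le|m|$, for all $\alpha$, $\omega$ and $m$ we have

$$w_m\ge K(\alpha)^{-|m|}\min_{1\le k\le|m|}\|k\omega\|^3,\qquad K(\alpha)=(1+2\alpha)(1+1/\alpha)^{C}, \tag{28}$$

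where $\|\cdot\|$ is the distance to the nearest integer.

For the Fibonacci chain only two kinds of cell occur.

- A cell with $\xi=\gamma^{-1}$ is not cut. It contributes a factor 1 to $c_m$ and becomes a cell of the second kind.
- A cell with $\xi=\gamma^{-2}$ is cut in the proportions $\gamma^2:\gamma^3:\gamma^2$, with digits $(3,1),(2,1),(3,2)$. The outer pieces are of the second kind and contribute $1/2$. The middle piece is of the first kind and contributes 1. The prefactor in Eq. (19) equals 1 at both cuts.

This gives a simple rule. Let $\nu=\{m\gamma\}$ with $m\ne0,-1$. If $\nu>\gamma^2$, put $e=0$ and $x=(\nu-\gamma^2)/\gamma$. If $\nu<\gamma^2$, put $e=1$ and $x=\nu/\gamma^2$. Iterate the map

$$x\mapsto\begin{cases}x/\gamma^2,&0<x<\gamma^2,\\(x-\gamma^2)/\gamma^3,&\gamma^2<x<\gamma,\\(x-\gamma)/\gamma^2,&\gamma<x<1,\end{cases}$$

until $x=\gamma^2$ or $x=\gamma$. If the outer branches are used $r$ times and the middle branch $r'$ times, then

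$$\mu_m=e+r+2r',\qquad c_m=2^{-r}. \tag{29}$$

The gaps with $\mu_m\le2$ are as follows.

| Labels $m$ | $\mu_m$ | Leading term of $w_m$ |
|---|---|---|
| $-1$ | $-1$ | $2\alpha$ |
| $1,\,-2$ | $0$ | $1$ |
| $2,\,-3$ | $1$ | $1/(2\alpha)$ |
| $3,\,4,\,-4,\,-5$ | $1$ | $1/(4\alpha)$ |
| $6,\,-7$ | $2$ | $1/(4\alpha^2)$ |
| $5,\,7,\,-6,\,-8$ | $2$ | $1/(8\alpha^2)$ |
| $8,\,9,\,11,\,12,\,-9,\,-10,\,-12,\,-13$ | $2$ | $1/(16\alpha^2)$ |

The first two rows are the gaps called $A$, $B$ and $C$ in [6]. The exponent is not monotone in $|m|$: for example, $\mu_{10}=3$ while $\mu_{11}=2$.

The number $g_\mu$ of gaps with exponent $\mu\ge0$ satisfies $g_\mu=2g_{\mu-1}+g_{\mu-2}$, with $g_0=2$ and $g_1=6$. Thus

$$g_\mu=(1+\sqrt2)^{\mu+1}+(1-\sqrt2)^{\mu+1},$$

which has the growth rate found for bands in [12]. Finally, $\delta_\mu=\gamma^{2+e+2r+3r'}$, so Lemma 2(iii) gives $\log_{1/\gamma}|m|=2r+3r'+O(1)$. Therefore

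$$\tfrac12\log_{1/\gamma}|m|-O(1)\le\mu_m\le\tfrac23\log_{1/\gamma}|m|+O(1).$$

Both coefficients are attained, by the gaps with $r'=0$ and $r=0$ respectively.

## IV. SUMMARY AND DISCUSSION

The exponent of a gap in the Kohmoto model is the round in which its label appears in an elementary subdivision of the unit interval. The digits of the same subdivision give the coefficient. This answers the question raised in [6], for every irrational frequency. For the golden mean it proves a two-factor hierarchy of the kind predicted in [11].

The estimate holds at every coupling, so it also gives an independent proof that all gaps are open [10], together with the lower bound (28). The method is to solve for each phase in terms of its two neighbours, as in the anti-integrable limit of Aubry and Abramovici [17]. Lemma 3 shows that this remains a contraction for every $\alpha>0$. Continuation in the coupling also appears in [10], where it proceeds downward from large values. Here it starts from the free chain.

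The form of the error in Eq. (3) cannot be improved as $\alpha\to0$. Since $|V_n|=\alpha$, every gap has $w_m\le2\alpha$. The left side of Eq. (3) is therefore at least $(\mu_m+1)\ln(1/\alpha)-O_{m,\omega}(1)$ in that limit. We have not optimized $C$, however, and the theorem does not give the slope with which a gap opens at weak coupling. Nor does it address the Lyapunov exponents inside the gaps, which were also examined in [6].
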